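\documentclass{amsart}

\title{On Levi flat hypersurfaces with positive normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\HH{\mathbb{H}}
\newcommand\F{\mathcal{F}}
\newcommand\fa{\mathfrak{a}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand{\pa}{\partial}
\newcommand{\opa}{\overline\pa}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ve}{\varepsilon}

\begin{document}

\begin{abstract}
We classify the smooth closed Levi flat hypersurfaces with positive normal bundle in arbitrary complex manifolds of dimension $\geq 3$: they are the boundaries of Hilbert modular cusps. In compact surfaces, the same holds for real analytic ones whose complement is 1-convex and whose Levi foliation is transversely affine without compact leaf.
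\end{abstract}

\maketitle

A real hypersurface $M$ in a complex manifold $X$ of dimension $n\geq 2$ is \emph{Levi flat} if it carries a foliation $\F$ by complex hypersurfaces, the \emph{Levi foliation}. Closed Levi flat hypersurfaces are expected to be rare, unless the holonomy of $\F$ has some degeneracy. The usual way of excluding degeneracy is to ask that the normal bundle be \emph{positive}, that is, have a hermitian metric of positive curvature along the leaves. This is automatic in $\mathbb{CP}^n$. When $n=2$, it holds as soon as $\F$ has no transverse invariant measure \cite[Theorem 3.4]{Canales}. When $X$ is compact, it makes $X\setminus M$ 1-convex \cite{Brunella}.

In the K\"ahler setting, these conditions lead to non-existence theorems. After Lins Neto's work \cite{LinsNeto} on $\mathbb{CP}^n$, real analytic Levi flat hypersurfaces in compact K\"ahler manifolds of dimension $\geq 3$ were excluded by Ohsawa \cite{Ohsawa} when the complement is 1-convex, and by Brunella \cite{Brunella} when the normal bundle is positive. Biard and Iordan \cite{BI} treated smooth hypersurfaces with positive normal bundle. In compact K\"ahler surfaces, Adachi and Biard \cite{AB}, extending a theorem of Canales \cite{Canales}, excluded the real analytic ones with 1-convex complement and transversely affine Levi foliation; see also \cite{ABB}. They pointed out that such hypersurfaces do exist in hyperbolic Inoue surfaces, and that few non-K\"ahler examples are known in any dimension.

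\medskip
In this paper we remove the K\"ahler assumption and find all the hypersurfaces that appear. They come from number fields. Let $K$ be a totally real field of degree $n$, with embeddings $\sigma_1,\dots,\sigma_n$. A \emph{cusp group} is a group $\Gamma$ of maps $\zeta\mapsto u\zeta+b$ of $K$, with $u$ a totally positive unit, whose translations form a free abelian group of rank $n$ and whose linear parts form a group of rank $n-1$. It acts on $\C^n$ through $\sigma_1,\dots,\sigma_n$. Denoting by $\HH$ the upper half plane, we put
\[
M_\Gamma:=(\HH^{n-1}\times\R)/\Gamma\ \subset\ Y_\Gamma:=(\HH^{n-1}\times\C)/\Gamma .
\]
Adding a Hilbert modular cusp point on each side of $M_\Gamma$ gives a compact normal space $\ol Y_\Gamma$. These spaces are classical: their desingularizations include the hyperbolic Inoue surfaces and their analogues studied by Sankaran \cite{Sankaran}. The hypersurface $M_\Gamma$ is closed and Levi flat, and its normal bundle is positive (Example \ref{ex:cusp}).

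\begin{Theorem}\label{thm:main}
Let $X$ be any complex manifold of dimension $n\geq 3$ and $M\subset X$ a connected orientable $C^\infty$ closed Levi flat hypersurface with positive normal bundle. Then there are a totally real field of degree $n$, a cusp group $\Gamma$, and a biholomorphism from a neighborhood of $M$ onto a neighborhood of $M_\Gamma$ that maps $M$ to $M_\Gamma$. If $X$ is compact and connected, it is a desingularization of $\ol Y_\Gamma$.
\end{Theorem}

\begin{Theorem}\label{thm:surface}
Let $X$ be any connected compact complex surface and $M\subset X$ a connected orientable real analytic closed Levi flat hypersurface whose complement is 1-convex. If the Levi foliation is transversely affine and has no compact leaf, the conclusion of Theorem \ref{thm:main} holds with $n=2$. In particular, $X$ is a possibly blown-up hyperbolic Inoue surface.
\end{Theorem}

Thus, in dimension $\geq 3$, a curvature inequality forces $M$ to be a real analytic torus bundle over a torus, and leaves only countably many possibilities for its CR structure. A non-orientable $M$ is handled by passing to a double cover of a tubular neighborhood. Theorem \ref{thm:surface} says that, in the absence of compact leaves, the non-K\"ahler example in \cite{AB} is essentially the only one.

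It is stated in \cite[Theorem 1.1]{Brinkschulte} that no hypersurface satisfies the assumptions of Theorem \ref{thm:main}. The short computation in Example \ref{ex:cusp} shows that the $M_\Gamma$ are exceptions to that statement, and Theorem \ref{thm:main} shows that there are no others. We make no use of \cite{Brinkschulte}.

The proofs in \cite{Canales,AB} end with a contradiction from the $\pa\opa$-lemma. Here that contradiction is the starting point. We show that $\F$ is transversely affine and extends to a compact space which, by the $\pa\opa$-lemma, is not Moishezon. Then we prove that the Bergman kernels of the leaves define a semipositive metric on the canonical bundle of the foliation. Away from $M$ this is Berndtsson's theorem \cite{Berndtsson}. The main difficulty is to cross $M$, whose neighborhoods are pseudoconcave; we do so by an estimate that holds on average over the leaves. The curvature must then be degenerate, and its kernel is a holomorphic foliation transverse to $\F$. The dynamics of this second foliation produces the number field. The idea of obtaining a second foliation from a degenerate leafwise canonical metric is taken from Brunella's work on Hilbert modular foliations \cite{Brunella03}; see also \cite{BB}.

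\medskip
We collect facts on Bergman kernels in \S\ref{sect:prelim}. The affine structure is constructed in \S\ref{sect:affine} and the transverse foliation in \S\ref{sect:bergman}. The theorems are proved in \S\ref{sect:proof}, and \S\ref{sect:example} contains examples. We write $m=n-1$ and $dd^c=i\pa\opa$, and abbreviate plurisubharmonic to psh.

\section{Bergman kernels}\label{sect:prelim}

We call an $m$-dimensional complex manifold $L$, possibly disconnected, \emph{$C_0$-hyperbolic} if it has a complete K\"ahler metric $dd^c\psi$ with $|d\psi|\leq C_0$ (cf. \cite{Gromov}). For small $a>0$, the function $-e^{-a\psi}$ is then negative and strictly psh. Hence $L$ contains no entire curve. Moreover, the $L^2$ holomorphic $m$-forms realize every jet at every point: apply the $L^2$ existence theorem \cite[Chap.~VIII]{Demailly} with a large multiple of $-e^{-a\psi}$, plus a cut-off logarithmic pole, as weight. In particular, the Bergman metric of $L$ is positive definite.

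Let $P$ be the Bergman projection on $L^2$ forms of type $(m,0)$. The Donnelly--Fefferman estimate \cite{DF,Gromov} says that $\|\alpha\|^2\leq C(\|\opa\alpha\|^2+\|\opa^*\alpha\|^2)$ for $(m,1)$-forms, where $C$ depends only on $m$ and $C_0$. Consequently $\|s-Ps\|\leq C\|\opa s\|$, and every $L^2$ form $g$ of type $(m,0)$ is written uniquely as
\begin{equation}\label{eq:hodge}
g=Pg+\opa^*\alpha(g),\qquad \opa\alpha(g)=0,\qquad \|\alpha(g)\|\leq C\|g\|.
\end{equation}

\begin{Lemma}\label{lem:approx}
Let $s\in\operatorname{Dom}\opa$ and $\alpha\in\operatorname{Dom}\opa^*$ be of types $(m,0)$ and $(m,1)$. Put $r=g-s-\opa^*\alpha$ and $\mathcal L=\|s\|^2+2\Re\langle s,r\rangle$. Then
\[
\bigl|\,\|Pg\|^2-\mathcal L\,\bigr|\leq C(\|\opa s\|^2+\|r\|^2).
\]
\end{Lemma}

\begin{proof}
We have $\|Pg\|^2=\|P(s+r)\|^2=\mathcal L+\|r\|^2-\|(1-P)(s+r)\|^2$.
\end{proof}

We shall use the following two theorems.

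\begin{Theorem}[Guan--Zhou \cite{GZ}]\label{thm:GZ}
Let $w$ be a holomorphic submersion from a Stein manifold to the disk $\{|c|<r\}$. Every $L^2$ holomorphic form $u$ of top degree on $w^{-1}(0)$ extends to a holomorphic family $(u_c)$ of such forms on the fibers, with $\int_{|c|<r}\|u_c\|^2\,d\lambda(c)\leq\pi r^2\|u\|^2$, where $\lambda$ is the Lebesgue measure.
\end{Theorem}

\begin{Theorem}[Popovici {\cite[Theorem 1.3]{Popovici}}]\label{thm:popovici}
Suppose that a line bundle on a compact complex $n$-manifold has a singular metric with curvature current $T\geq0$, whose absolutely continuous part satisfies $\int T_{ac}^n>0$. Then the bundle is big, and so the manifold is Moishezon.
\end{Theorem}

\section{Transversely affine structure}\label{sect:affine}

In this section and the next, $M$ is a connected orientable closed Levi flat hypersurface with positive normal bundle. We assume either that $n\geq3$ and $M$ is smooth, or that $X$ is a compact surface and $\F$ is real analytic and transversely affine.

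In oriented foliated charts $(z,t_j)$, write the metric of the normal bundle as $|\pa/\pa t_j|=e^{-\psi_j}$. Positivity means that the $\psi_j$ are strictly psh along the leaves. They define a leafwise K\"ahler metric $\omega$, with volume element $dV$, and a global measure $d\nu=e^{-\psi_j}dt_j\,dV$ on $M$.

\begin{Proposition}\label{prop:affine}
If $n\geq3$, then $\F$ has a smooth transversely affine structure.
\end{Proposition}

\begin{proof}
We use leafwise $L^2$ theory as in \cite{OS}; compare the vanishing of the Baum--Bott class in \cite{ABr}. By a partition of unity, choose smooth real functions $\theta_j$ with
\begin{equation}\label{eq:cocycle}
\theta_j=\theta_k\,h'+h''/h'\qquad\text{where } t_k=h(t_j).
\end{equation}
Their leafwise differentials define a leafwise closed 1-form $\beta=d_\F\theta_j\otimes dt_j$ with values in the conormal bundle.

For conormal-valued forms, the $L^2(\nu)$ norm is locally $\int|u|^2e^{\psi_j}dV\,dt_j$. The weight $e^{\psi_j}$ has curvature $-\omega$. The Bochner--Kodaira--Nakano identity, integrated over $M$, therefore gives
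\[
\|u\|^2\leq\|\opa_\F u\|^2+\|\opa_\F^*u\|^2\qquad\text{in leafwise bidegree $(p,q)$, }p+q<m.
\]
By Friedrichs' lemma this holds whenever the three terms are finite. Since $m\geq2$, the case $(0,1)$ gives an $L^2$ section $f=f_j\,dt_j$ with $\opa_\F f=\beta^{0,1}$. Locally $f$ is the sum of a smooth function and a leafwise holomorphic $L^2$ function, so $d_\F f\in L^2$. The form $\beta-d_\F f$ is leafwise holomorphic of type $(1,0)$, and vanishes by the case $(1,0)$.

Replacing $\theta_j$ by $\theta_j-\Re f_j$, we get a locally integrable function $\theta$ on a complete transversal such that $\theta=(\theta\circ h)h'+h''/h'$ almost everywhere, for every holonomy map $h$. We claim that $\theta$ is smooth.

On a leafwise ball of fixed small radius, the maximum of $\psi_j$ exceeds its value at the center by a fixed positive amount. Hence from every point there start leafwise paths with arbitrarily contracting holonomy. Fix a relatively compact complete transversal $T$. By compactness, finitely many holonomy maps with values in $T$ and derivative $<1/2$ have domains covering $\ol T$. On any short interval $I\subset T$ we can compose them indefinitely, obtaining maps $h_k$ with $h_k'<2^{-k}$. Then
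\[
\int_I|\theta-h_k''/h_k'|=\int_{h_k(I)}|\theta|\longrightarrow0.
\]
By the chain rule, $h_k''/h_k'=\sum_{l<k}(\eta_l\circ h_l)h_l'$, where the $\eta_l$ belong to a finite set of smooth functions. Induction on $r$ gives $\|h_l'\|_{C^r}=O(2^{-l})$, so the series converges in every $C^r$. This proves the claim. The increasing solutions of $x''/x'=\theta$ are affine transverse coordinates.
\end{proof}

Let $\Gamma\subset\mathrm{Aff}^+(\R)$ be the holonomy group of the affine structure, $\wh M\to M$ the associated Galois cover, and $x\colon\wh M\to\R$ the developing map. Define $\psi$ on $\wh M$ by $|\pa/\pa x|=e^{-\psi}$. Then
\begin{equation}\label{eq:equiv}
x\circ\gamma=\chi(\gamma)x+b(\gamma),\qquad\psi\circ\gamma=\psi+\log\chi(\gamma)\qquad(\gamma\in\Gamma).
\end{equation}
Put $\Lambda=\ker\chi$ and $U=\chi(\Gamma)$.

\begin{Lemma}\label{lem:nonabelian}
Both $\Lambda$ and $U$ are non-trivial.
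\end{Lemma}

\begin{proof}
By the maximum principle, $M$ carries no leafwise strictly psh function. So $\psi$ does not descend to $M$, and $U\neq1$. If $\Lambda$ is trivial, $\Gamma$ fixes a point $x_0\in\R$. If $x$ omits $x_0$, then $\psi-\log|x-x_0|$ descends to $M$. Otherwise $x^{-1}(x_0)/\Gamma$ is a compact complex manifold with an exact K\"ahler form $d(d^c\psi)$. Both cases are impossible.
\end{proof}

\begin{Proposition}\label{prop:global}
A neighborhood $W$ of $M$ embeds in a connected compact normal space $\ol X$ such that $\Omega=\ol X\setminus M$ is Stein. There is a finite set $\Sigma\subset\Omega$, with smooth complement $X^\circ=\ol X\setminus\Sigma$, having the following properties.
\begin{enumerate}
\item The cover $\wh M\to M$ extends to a $\Gamma$-cover $\wh X\to X^\circ$, and $x$ extends to an equivariant holomorphic submersion $w\colon\wh X\to\C$. In particular, $M$ is real analytic.
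\item The metric $\omega$ extends to a smooth $\Gamma$-invariant metric along the fibers $L_c=w^{-1}(c)$, for which they are all $C_0$-hyperbolic with the same $C_0$.
\item Let $\pi\colon X'\to\ol X$ be a resolution, isomorphic over $X^\circ$, with an effective divisor $D$ supported on all of $\pi^{-1}(\Sigma)$ such that $-D$ is $\pi$-ample. The flat line bundle $N$ defined by $\chi$ extends to a flat bundle on $X'$, and $X'$ is not Moishezon.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $W$ be a tubular neighborhood and $\wh W$ its $\Gamma$-cover. Extend $\psi$ and $x$ smoothly to $\wh W$, keeping \eqref{eq:equiv}. We choose the extension $\wt x$ of $x$ so that $\opa\wt x$ vanishes to infinite order on $\wh M$, and holomorphic if $n=2$. Put $y=\Im\wt x$. The functions $\delta=|y|e^{-\psi}$ and $\tau=-\log\delta$ descend to $W$ and $W\setminus M$, and
\[
dd^c\tau=dd^c\psi+y^{-2}\,i\pa y\wedge\opa y+O(\delta).
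\]
So, near $M$, the form $dd^c\tau$ is a K\"ahler metric which dominates a hermitian metric of $W$ and for which $|d\tau|$ is bounded.

If $n\geq3$, the filling theorem of Rossi and Andreotti--Siu \cite{Rossi,AS} says that each side of $M$ in $W$, after shrinking, is the complement of a compact set in a normal Stein space. This gives $\ol X$. If $n=2$, we take the Remmert reduction of $X\setminus M$. Let $\Sigma$ be a finite set containing the singular points and, if $n=2$, the images of the contracted curves.

A regularized maximum gives a smooth strictly psh function $\tau_1$ on $\Omega$ equal to $\tau$ near $M$. At each point of $\Sigma$, add to $\tau_1$ a small multiple of a cut-off of $-\log(-\log|z|^2)$, where $z$ is a local embedding. We obtain a proper strictly psh function $\wt\tau\colon\Omega\setminus\Sigma\to\R$ such that $dd^c\wt\tau$ is complete and $|d\wt\tau|$ is bounded. By Morse theory, $X^\circ$ is obtained from $W$ by attaching cells of dimension $\geq n$. Hence $\pi_1(M)\to\pi_1(X^\circ)$ is onto, and bijective if $n\geq3$.

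For any resolution as in (3), the components of $D$ have independent classes in $H^2(X';\R)$, by the negativity lemma. Hence $H^1(X';\R)=H^1(X^\circ;\R)$, and positive characters of $\pi_1(X^\circ)$ extend to $\pi_1(X')$.

\smallskip
(1) Let $n\geq3$. Then $\wh X$ and $N$ are defined. For large $k$, the bundle $N(kD)$ has a smooth metric $h_0$ on $X'$ with negative curvature near $D$. For large $A$, the metric $h_0e^{A\tau_1\circ\pi}$ has curvature $-\omega'$, where $\omega'$ is a complete K\"ahler metric on $\pi^{-1}(\Omega)$, comparable to $dd^c\tau$ near $M$.

Let $\kappa$ be a cut-off function supported in $W$ and equal to $1$ near $M$. The $(1,1)$-form $f=\opa(\kappa\,\pa\wt x)$ has values in $N(kD)$, is $\opa$-closed, and vanishes to infinite order on $M$. Since $1+1<n$, the Akizuki--Nakano inequality gives an $L^2$ solution of $\opa u=f$ on $\pi^{-1}(\Omega)$. The weight is $\delta^{-A}$ near $M$, so interior estimates on balls of radius comparable to $\delta$ give $u=O(\delta)$ if $A$ is large.

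Thus $\varpi=\kappa\,\pa\wt x-u$ is an $N$-valued 1-form on $X^\circ$, continuous everywhere and holomorphic off $M$. It is therefore holomorphic. Its pull-back to $M$ is $dx$. The holomorphic 2-form $d\varpi$ pulls back to zero on a real hypersurface, so it vanishes. As $\pi_1(\wh M)\to\pi_1(\wh X)$ is onto, $\varpi$ has a primitive $w$ on $\wh X$ extending $x$. It is equivariant by the identity theorem.

Let $n=2$. The foliation defined by $d\wt x$ and the integrable connection on its normal bundle extend to $X^\circ$, by the Bochner--Hartogs argument in the proof of \cite[Theorem 1]{AB}; that argument does not use the K\"ahler assumption. So $d\wt x$ extends as a closed form $\varpi$ with values in a flat bundle. The monodromy group of its primitive $w$ is $\Gamma$, because $\pi_1(M)\to\pi_1(X^\circ)$ is onto.

In both cases $\varpi$ is meromorphic along $D$, by Hartogs' theorem on the normal space $\ol X$. The closure of its zero set is a compact analytic subset of $\Omega$, hence finite. We add it to $\Sigma$, and redefine $y$, $\tau$ and $\wt\tau$ using $\wt x=w$.

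\smallskip
(2) A component of $L_c$ lies either in $\wh M$ or over $\Omega$. We use the potential $\psi$ in the first case and $\wt\tau$ in the second. Near $M$ we have $\wt\tau=\psi-\log|y|$, and $y$ is constant on the fibers, so the metrics fit together smoothly.

\smallskip
(3) Take a smooth metric on $N$ over $X'$ equal to $e^{-2\psi}$ near $M$. Its curvature is exact, since $N$ is flat. If $X'$ were Moishezon, the $\pa\opa$-lemma would make this curvature $dd^c$ of a function. That function would be leafwise strictly psh on $M$, which is impossible.
\end{proof}

\section{Variation of the leafwise Bergman kernel}\label{sect:bergman}

We work in polydisks of $\wh X$ with coordinates $(z,w)$, and trivialize the $m$-forms on the fibers by $dz_1\wedge\dots\wedge dz_m$. Let $B(z,z';w)$ be the Bergman kernel of $L_w$. A \emph{jet family} is a family of functionals
\[
\xi_w(u)=\sum_Ic_I(w)\,\pa_z^Iu(z(w))
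\]
on the Bergman spaces of the $L_w$, where the sum is finite and $c_I$ and $z(w)$ are holomorphic. The function $F(w)=\|\xi_w\|^2$ is obtained by applying $\xi_w$ and $\ol{\xi_w}$ to $B$.

\begin{Proposition}\label{prop:subharmonic}
For every jet family, $F$ is continuous and subharmonic.
\end{Proposition}

\begin{proof}
The statement is local in $w$. By the mean value formula, $\xi_w=\langle\,\cdot\,,g_w\rangle$, where $g_w$ is a smooth family of $(m,0)$-forms with support in a fixed compact part of the polydisk. Thus $F(w)=\|Pg_w\|^2$. The constants of \S\ref{sect:prelim} are the same for all the fibers.

\smallskip
\emph{Step 1. Continuity.} Fix $c$. By completeness, we may approximate $Pg_c$ and $\alpha(g_c)$ by smooth compactly supported forms $s$ and $\alpha$, so that $\|\opa s\|$ and $\|r\|$ in Lemma \ref{lem:approx} are as small as we like. Transport $s$ and $\alpha$ to the nearby fibers by a smooth trivialization near their supports, and take their components of types $(m,0)$ and $(m,1)$. The quantities $\|\opa s\|$, $\|r\|$ and $\mathcal L$ are continuous in $w$. So $F$ is continuous at $c$.

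\smallskip
\emph{Step 2. Subharmonicity away from $\wh M$.} We follow \cite{GZ}. Suppose that $(z(c),c)$ lies over a point $p\in\Omega$. Choose $f\in\mathcal O(\Omega)$ vanishing on $\Sigma$ and not at $p$. The part of $\wh X$ lying over $\Omega\setminus\{f=0\}$ is a covering of a Stein manifold, hence is Stein. Apply Theorem \ref{thm:GZ} to it, over a small disk centered at $c$, and to a form $u$ in the Bergman space of $L_c$. For almost every $w$, the resulting $u_w$ extends to an element of the Bergman space of $L_w$ with the same norm. The function $\xi_w(u_w)$ is holomorphic. The mean value property and the Cauchy--Schwarz inequality show that $|\xi_c(u)|^2/\|u\|^2$ is at most the mean of $F$ over the disk. Hence so is $F(c)$.

\smallskip
From now on the polydisk is centered on $\wh M$, which it meets along $\{\Im w=0\}$. Let $I\subset\R$ be a compact interval in the domain of $F$.

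\smallskip
\emph{Step 3. An integrability property.} For $x\in I$, put $s_x=Pg_x$ and $\alpha_x=\alpha(g_x)$. Define a function on the part of $\wh M$ lying over $I$ by
\[
E=|s_x|^2+|\nabla s_x|^2+|\alpha_x|^2+|\nabla\alpha_x|^2 ,
\]
where $\nabla$ is the leafwise covariant derivative. Its integrals over the fibers are bounded. We claim that also
\begin{equation}\label{eq:transport}
\int E\,d\nu=\int_I\int_{L_x}Ee^{-\psi}\,dV\,dx<\infty .
\end{equation}

Let $p\in\wh M$, and let $L(p)$ be its leaf. Suppose that $g\in L^2(L(p))$ vanishes on the unit ball centered at $p$. On this ball, $s=Pg$ and $\alpha=\alpha(g)$ solve the elliptic system $\opa s=0$, $\opa\alpha=0$, $\opa^*\alpha=-s$. The leaves of $\wh M$ have uniformly bounded geometry. So, by \eqref{eq:hodge}, the 1-jets of $s$ and $\alpha$ at $p$ are uniformly bounded linear functions of $g$. They are given by a kernel $k(p,q)$, which we take to be zero for $q$ in the ball, with
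\[
\int_{L(p)}|k(p,q)|^2\,dV(q)\leq C.
\]
This kernel comes from the functional calculus of the leafwise Laplacian, so $|k|$ is measurable and $\Gamma$-invariant.

Let $S\subset\wh M$ be a compact set containing the supports of the $g_x$. The points at leafwise distance $\leq1$ from $S$ form a compact set, on which $E$ is bounded by elliptic estimates. At the other points,
\[
E(p)\leq C\int_{L(p)}1_S(q)\,|k(p,q)|^2\,dV(q).
\]
The measure $\nu$ is $\Gamma$-invariant. Hence the integral over $\wh M$ of the right hand side equals
\[
C\int_{\wh M/\Gamma}\int_{L(p)}\sum_{\gamma\in\Gamma}1_S(\gamma q)\,|k(p,q)|^2\,dV(q)\,d\nu(p),
\]
which is finite because $\sum_\gamma1_S\circ\gamma$ is bounded. This proves \eqref{eq:transport}.

Put $R_\ve(x)=\int_{L_x}\min(1,\ve^2e^{-2\psi})E\,dV$. By dominated convergence,
\begin{equation}\label{eq:small}
\frac1\ve\int_IR_\ve\,dx=\int\min(e^\psi/\ve,\ \ve e^{-\psi})\,E\,d\nu\longrightarrow0\qquad(\ve\to0).
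\end{equation}

\smallskip
\emph{Step 4. The second difference across $\wh M$.} Choose a $\Gamma$-invariant real vector field $Z$ on $\wh W$ with $dw(Z)=ie^\psi$. Let $\Phi_t$ be the flow of $e^{-\psi}Z$. In a chart of fixed size centered at $p\in\wh M$, this field is $e^{-\psi(p)}$ times a field with uniformly bounded derivatives. So there is a constant $C_1$ such that, for $|t|\leq\ve$, the map $\Phi_t$ embeds $L_x\cap\wh M\cap\{\psi\geq\log\ve+C_1\}$ properly in $L_{x+it}$. For the same reason, the pull-backs by $\Phi_t$ of the complex structure and of the metric of $L_{x+it}$, together with their leafwise derivatives, have $j$-th derivatives in $t$ of size $O(e^{-j\psi})$.

Let $\kappa$ be a fixed smooth function of $\psi-\log\ve$, equal to $0$ on $(-\infty,C_1+1]$ and to $1$ on $[C_1+2,\infty)$. Let $s^t$ and $\alpha^t$ be the components of types $(m,0)$ and $(m,1)$ of $(\Phi_t)_*(\kappa s_x)$ and $(\Phi_t)_*(\kappa\alpha_x)$, extended by zero. They belong to the domains of $\opa$ and $\opa^*$, since $L_{x+it}$ is complete. Let $r^t$ and $\mathcal L(t)$ be the corresponding quantities of Lemma \ref{lem:approx} for $g_{x+it}$.

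At $t=0$, both $\opa s^t$ and $r^t$ vanish where $\kappa=1$. The function $\ve e^{-\psi}$ is bounded below where $\kappa\neq1$, and bounded above where $\kappa\neq0$. Also, $\mathcal L(t)$ is the integral of a quadratic expression in $\kappa s_x$, $\kappa\alpha_x$ and $\nabla(\kappa\alpha_x)$, plus a term involving $g_{x+it}$, which has fixed compact support. The above bounds on the coefficients give, for $|t|\leq\ve$ and $\ve$ small,
\[
\|\opa s^t\|^2+\|r^t\|^2+\ve^2|\mathcal L''(t)|\leq C(R_\ve(x)+\ve^2).
\]
Apply Lemma \ref{lem:approx} at $t=0$ and $t=\pm\ve$, and then \eqref{eq:small}. We get
\begin{equation}\label{eq:second}
\int_I|F(x+i\ve)+F(x-i\ve)-2F(x)|\,dx=o(\ve).
\end{equation}

Let $F_1$ be the convolution of $F$ with a mollifier in the variable $x$ alone. It is subharmonic off the real axis, and $\pa_x^2F_1$ is bounded. So $y\mapsto F_1(x+iy)+Cy^2$ is convex on each side of $0$. By \eqref{eq:second}, its one-sided derivatives at $0$ are finite and equal. Hence $\Delta F_1$ is a measure with no mass on the real axis, and $F_1$ is subharmonic. Letting the mollifier shrink, we conclude that $F$ is subharmonic.
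\end{proof}

By polarization and Cauchy's estimates, $B$ is continuous together with all its derivatives in $z$ and $\ol z'$. Put $\varphi=\log B(z,z;w)$. The jet families $e^{h(w)}u(z(w))$, with $h$ holomorphic, show that $\varphi$ is subharmonic on holomorphic graphs. So $\varphi$ is continuous and psh. It is the weight of a metric on the canonical bundle $K_{X^\circ}\otimes N$ of the foliation, and its leafwise Hessian $(\varphi_{i\bar j})$ is the Bergman metric.

\begin{Proposition}\label{prop:MA}
We have $(dd^c\varphi)^n=0$ on $X^\circ$, in the sense of Bedford--Taylor.
\end{Proposition}

\begin{proof}
Suppose that this fails on a coordinate ball $\{|\zeta|<1\}\Subset X^\circ$. Let $u$ be the continuous psh solution of $(dd^cu)^n=0$ with the same boundary values as $\varphi$ \cite{BT}. Then $u\geq\varphi$ and $u\neq\varphi$. On the ball, replace $\varphi$ by $\max(\varphi,\,u+\eta(|\zeta|^2-2))$, with $\eta>0$ small. Nothing changes near the sphere, so we get a new psh weight $\varphi'$. It is strictly psh on a non-empty open set.

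Let $\mathcal K=K_{X'}\otimes N$. For large $k$, the bundle $\mathcal K^{-1}(-kD)$ is generated near $D$ by finitely many sections $f_j$. Regard them as sections of $\mathcal K^{-1}$. Then $\varphi'+\log|f_j|^2$ is a psh function on a punctured neighborhood of $\Sigma$ in the normal space $\ol X$, so it is bounded above near $\Sigma$. Thus $\varphi'$ defines a psh weight on $\mathcal K(kD)$ over all of $X'$. By Theorem \ref{thm:popovici}, $X'$ is Moishezon. This contradicts Proposition \ref{prop:global}.
\end{proof}

\begin{Proposition}\label{prop:field}
There is a holomorphic vector field $v$ on $\wh X$ with $dw(v)=1$ and $\gamma_*v=\chi(\gamma)v$, whose local flow preserves the Bergman metrics of the fibers.
\end{Proposition}

\begin{proof}
In a polydisk, let $B_\ve$ be the convolution of $B$ with a mollifier in $w$. It is smooth, and Proposition \ref{prop:subharmonic} still holds for it. The psh functions $\varphi_\ve=\log B_\ve(z,z;w)$ converge to $\varphi$ locally uniformly, with all their leafwise derivatives. We drop the index $\ve$ for a moment; the constants below do not depend on it. Summing over repeated indices, define $a^i$ and $c\geq0$ by
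\begin{equation}\label{eq:lift}
\varphi_{w\bar j}+a^i\varphi_{i\bar j}=0,\qquad\varphi_{w\bar w}+a^i\varphi_{i\bar w}=c.
\end{equation}
The determinant of the full Hessian is $c\det(\varphi_{i\bar j})$. So $c\to0$ in $L^1_{loc}$, by Proposition \ref{prop:MA} and the continuity of the Monge--Amp\`ere operator. Since $|a|^2\leq C\varphi_{w\bar w}$, the functions $a^i$ and $\varphi_{i\bar w}$ are bounded in $L^2_{loc}$.

We claim that $|\pa_{\bar j}a^i|^2\leq Cc$. Center the coordinates at the point considered, replace $z$ by $z-a(0)w$, and multiply the frame by the exponential of an affine function. We may thus assume that $a$, $\varphi$ and $d\varphi$ vanish at $0$. This does not change $c$ or $\pa_{\bar j}a^i$ at $0$, and the leafwise derivatives of the kernel at $0$ remain bounded. Subharmonicity for the jet family $u(0)+w\,t_{ij}\pa_i\pa_ju(0)$ gives
\[
0\leq c+2\Re(t_{ij}\varphi_{ij\bar w})+C|t|^2\qquad\text{for all }(t_{ij}).
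\]
So $|\varphi_{w\bar i\bar j}|^2\leq Cc$. By \eqref{eq:lift}, $\varphi_{w\bar i\bar j}=-\varphi_{k\bar i}\,\pa_{\bar j}a^k$ at $0$, and the claim follows.

Hence $\pa_{\bar j}a^i\to0$ in $L^2_{loc}$. Differentiate the two equations \eqref{eq:lift} with respect to $\ol w$ and $\ol z_j$ respectively, and subtract:
\[
\varphi_{i\bar j}\,\pa_{\bar w}a^i=\varphi_{i\bar w}\,\pa_{\bar j}a^i-\pa_{\bar j}c .
\]
The inverse of $(\varphi_{i\bar j})$ has bounded leafwise derivatives. So $\pa_{\bar w}a^i\to0$ as distributions.

Any weak $L^2_{loc}$ limit of $a$ is therefore holomorphic, and it satisfies the first equation of \eqref{eq:lift} for the original $\varphi$. That equation determines $v=\pa_w+a^i\pa_i$ uniquely and intrinsically. So $v$ is globally defined, and $\gamma_*v=\chi(\gamma)v$. In coordinates where $v=\pa_w$, the equation reads $\varphi_{w\bar j}=0$, which shows that $\varphi_{i\bar j}$ does not depend on $w$.
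\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:surface}}\label{sect:proof}

We first check that the normal bundle is positive under the assumptions of Theorem \ref{thm:surface}. If it is not, $\F$ has a transverse invariant measure \cite[Theorem 3.4]{Canales}. Since $\F$ is transversely affine without compact leaf, it is then defined by a closed 1-form, by Ghys' theorem \cite[Th\'eor\`eme 2.8]{Ghys}; see \cite{Canales,AB}. As at the end of the proof of \cite[Theorem 1]{AB}, write this form as $f(t)dt$ in affine coordinates. The small non-zero levels of $f(\Re w)\Im w$ are compact unions of complex curves close to $M$. This contradicts 1-convexity.

So \S\ref{sect:affine} and \S\ref{sect:bergman} apply to both theorems, and we prove them together. On the leaves of $\wh M$ the Bergman metric is continuous and $\Gamma$-invariant, hence uniformly equivalent to $\omega$.

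\medskip
\emph{Step 1. $\wh M$ is a product.} The real flow of $v$ preserves $\wh M$, and $x$ increases along it at unit speed. The field $e^\psi v$ is $\Gamma$-invariant, hence bounded on $\wh M$. So an orbit can be continued for as long as $\psi$ stays bounded below on it.

Consider a leafwise path. Its Bergman length is preserved by the flow, so the oscillation of $\psi$ on it stays bounded. Hence the whole path can be moved for as long as one of its points can. It follows that the interval of values taken by $x$ on an orbit is locally constant on $\wh M$, and therefore constant. This interval is invariant under $\Lambda\neq1$, so it is $\R$. We obtain a real analytic CR isomorphism
\[
\wh M\simeq L\times\R,\qquad\gamma(z,x)=(g_\gamma z,\ \chi(\gamma)x+b(\gamma)),
\]
where $L$ is a connected complex manifold and $g_\gamma\in\Aut(L)$.

\medskip
\emph{Step 2. The closure of the holonomy.} This step is modeled on Carri\`ere's description of Riemannian flows \cite{Carriere}. Because $L$ has a Bergman metric, $\Aut(L)$ is a Lie group acting properly. Let $G$ be the closure of $\{g_\gamma\}$, and $A$ its identity component. Put $\Lambda_0=\{\gamma\mid g_\gamma\in A\}$.

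A non-trivial element of $\Gamma$ moves every point of $\wh M$ by a distance bounded below. If $\chi(\gamma)\neq1$, then $\gamma$ fixes a point of $\R$, so $g_\gamma$ moves every point of $L$ by a distance bounded below. Hence $\gamma\in\Lambda$ whenever $g_\gamma$ is near the identity. A dense subgroup of $A$ is generated by its elements near the identity. Therefore $\Lambda_0\subset\Lambda$, the group $A$ is abelian, and it commutes with $g_\gamma$ for $\gamma\in\Lambda$. Moreover, $\chi$ factors through $\Gamma/\Lambda_0=G/A$.

The group $G\ltimes_\chi\R$ acts properly on $L\times\R$, and its discrete subgroup $\Gamma$ acts cocompactly. So $\Gamma$ is cocompact in $G\ltimes_\chi\R$, and $\Lambda_0$ is a cocompact lattice in the open subgroup $A\times\R$.

Average $\psi$ over the compact group $(A\times\R)/\Lambda_0$. From now on, $\psi$ is thus an $A$-invariant strictly psh function on $L$ which satisfies \eqref{eq:equiv}. The metric $\omega=dd^c\psi$ is $\Gamma$-invariant on $\wh M$, so $L$ is again $C_0$-hyperbolic for some $C_0$.

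\medskip
\emph{Step 3. The number field.} Let $V=\fa\oplus\R e$ be the Lie algebra of $A\times\R$, where $e=\pa/\pa x$. The preimage $\Delta$ of $\Lambda_0$ under the exponential map is a lattice in $V$. The adjoint action of $\Gamma$ factors through $U$ and preserves $\Delta$ and $\fa$, and $\Ad_\gamma e=\chi(\gamma)e$. Hence $U$ consists of units of a number field $K=\Q(U)\subset\R$.

The subgroup $\Delta+\R e$ is dense in $V$, so no proper rational subspace contains $e$. An element of the group algebra $\Q[U]$ which vanishes in $K$ kills $e$, hence kills $V$. Thus $V_\Q=\Delta\otimes\Q$ is a $K$-vector space. Its dimension over $K$ is the real dimension of the $\chi$-eigenspace of $V$.

We claim that this eigenspace is $\R e$. Let $\xi\in\fa$ satisfy $\Ad_\gamma\xi=\chi(\gamma)\xi$, and regard $\xi$ as a vector field on $L$. The field $e^\psi\xi$ is $\Gamma$-invariant on $\wh M$, so $|\xi|\leq Ce^{-\psi}$. Since $\psi$ is psh and invariant under $\xi$, it is convex along the orbits of $J\xi$. In particular it is bounded below on bounded time intervals, and so $J\xi$ is complete. The complex orbits of $\xi$ are then entire curves in $L$, and $\xi=0$.

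Hence $V_\Q$ is a $K$-line, and $\dim V=d:=[K:\Q]$. We have $d\geq2$, because $U\neq1$. The kernel of the exponential map lies in $\fa$ and spans a $K$-subspace of $V_\Q$, so it is zero. Thus $A=\fa$ is a vector group, and $\Lambda_0=\Delta$. The action of $A$ on $L$ is proper, hence free. Finally, $\fa=\bigoplus_\sigma\fa_\sigma$, where $\sigma$ runs over the archimedean places of $K$ other than the given real one, and $u\in U$ acts on $\fa_\sigma\simeq\R$ or $\C$ by $\sigma(u)$.

\medskip
\emph{Step 4. The degree of $K$ is $n$.} The moment map $\mu\colon L\to\fa^*$, defined by $\mu(\xi)=d^c\psi(\xi)$, is $A$-invariant and $\Gamma$-equivariant. It is a submersion, since $A$ acts freely. The $A$-orbits are isotropic, so $j:=n-d\geq0$. We regard $\mu$ and $\omega$ as defined on $\wh M$. The fibers of $\mu$ then have dimension $d+2j$, and on them the kernel of $\omega$ is the tangent space of the $V$-orbits.

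We construct a closed $d$-form which is a volume form on these orbits. The map $b\colon\Lambda_0\to\R$ extends to a $K$-linear injection $V_\Q\to\R$. Let $p$ be a $K$-linear left inverse. The formula $\gamma\cdot\xi=\Ad_\gamma\xi+p(b(\gamma))$ defines an affine action of $\Gamma$ on $V$ which extends the translations by $\Lambda_0$. Choose a smooth $\Gamma$-equivariant map $f_0\colon\wh M\to V$, and put
\[
f(q)=\int_{V/\Lambda_0}\bigl(f_0(\xi\cdot q)-\xi\bigr)\,d\xi ,
\]
where $d\xi$ is the Haar probability measure. This map is equivariant under both $\Gamma$ and $V$. The pull-back $\vartheta$ by $f$ of a constant volume form is as required. It is $\Gamma$-invariant up to sign, since $\det\Ad_\gamma=\pm1$.

Write $\mu=(\mu_\sigma)$; the group $\Gamma$ multiplies each $\mu_\sigma$ by constants. Choose a minimal set $S$ of places such that
\[
Z_S=\{q\in\wh M\mid\mu_\sigma(q)=0\text{ for all }\sigma\notin S\}
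\]
is non-empty. This is a closed $\Gamma$-invariant submanifold. By minimality, $\mu_\sigma$ has no zero on $Z_S$ for $\sigma\in S$. Let $\varrho$ be the exterior product, over $\sigma\in S$, of the closed invariant forms $d\mu_\sigma/\mu_\sigma$ for real $\sigma$, and $i\,d\mu_\sigma\wedge d\ol\mu_\sigma/|\mu_\sigma|^2$ for complex $\sigma$.

Then $\varrho\wedge\vartheta\wedge\omega^j$ is a volume form on $Z_S$. It descends to the compact quotient of $Z_S$ by a subgroup of index $\leq2$ in $\Gamma$. If $j\geq1$, it is, up to sign, the differential of $\varrho\wedge\vartheta\wedge d^c\psi\wedge\omega^{j-1}$, which also descends. This contradicts Stokes' formula. So $d=n$.

\medskip
\emph{Step 5. Identification of $L$ and $\Gamma$.} The $A$-orbits are now Lagrangian, so $\fa$ provides a frame of commuting holomorphic vector fields on $L$. Let $\zeta$ be the dual closed holomorphic 1-form, with values in $\fa\otimes\C$. The form $\Im\zeta$ defines a flat affine structure on $L/A$, for which $\psi$ has positive definite Hessian.

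The discrete group $G/A$ acts on $L/A$ properly, cocompactly and affinely. It also acts freely. Indeed, an element $g\in G$ fixing a point of $L$ lies in a compact subgroup, so $\chi(g)=1$ and $g$ commutes with $A$. It then fixes a totally real submanifold of dimension $m$, and is the identity.

The quotient is thus a compact flat affine manifold, on which the closed form $d\psi$ has positive definite covariant derivative. By Koszul's theorem \cite{Koszul}, the universal cover of such a manifold develops bijectively onto a convex open set $O\subset\fa$ containing no line. No non-trivial translation preserves $O$. The linear holonomy factors through the surjections from the fundamental group to $G/A$ and from $G/A$ to $U$, so both are isomorphisms. Hence $L/A=O$ and $\Lambda=\Lambda_0$.

The free abelian group $U$ acts freely and cocompactly on $O$, so its rank is $n-1$. By Dirichlet's unit theorem, $K$ is totally real. Take as origin of $\fa$ the common fixed point of the affine action of $U$; it exists because $U$ is abelian and its non-trivial elements do not have the eigenvalue $1$. The totally positive elements of $U$ form a lattice in the group of positive diagonal matrices. So the convex hull of the orbit of a point with non-zero coordinates is the open orthant containing that point. The convex hull of two different orthants contains a line. Therefore $O$ is a single orthant, and all the elements of $U$ are totally positive.

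A primitive of $\zeta$ now identifies $L$ with $\fa+iO\simeq\HH^{n-1}$. The group $\Gamma$ acts on $\HH^{n-1}\times\R$ by real affine maps with linear parts $(\sigma_1(u),\dots,\sigma_n(u))$, and $\Lambda$ is a lattice in $\R^n$ spanning a $K$-line. Move the origin of $\R^n$ to the fixed point of some $\gamma_0\notin\Lambda$. Taking commutators with $\gamma_0$ shows that the translation part of every $\gamma\in\Gamma$ lies in $\Lambda\otimes\Q$. Rescale the coordinates by positive constants so that $(1,\dots,1)\in\Lambda$. Then $\Lambda\otimes\Q=K$, and $\Gamma$ is a cusp group.

We have obtained a real analytic CR isomorphism $M\simeq M_\Gamma$. It extends to a biholomorphism of neighborhoods. If $X$ is compact and connected, the function $\tau$ shows that $X\setminus M$ is 1-convex. Its Remmert reduction and $\ol Y_\Gamma\setminus M_\Gamma$ are normal Stein spaces which agree outside compact sets. By Hartogs' theorem they are isomorphic. Hence $X$ is a desingularization of $\ol Y_\Gamma$. \qed

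\section{Examples}\label{sect:example}

The first example shows that every cusp group occurs in our theorems.

\begin{Example}[Hilbert modular cusps, cf. \cite{Sankaran,vdG}]\label{ex:cusp}
Let $\Gamma$ be a cusp group, for instance the group of all $\zeta\mapsto u\zeta+b$ with $b$ an integer and $u$ a totally positive unit of $K$. Write $(z_1,\dots,z_{n-1},w)$ for the coordinates of $\HH^{n-1}\times\C$, and $y_j=\Im z_j$. The units act on $(y_1,\dots,y_{n-1})$ as a lattice in $\R_{>0}^{n-1}$, and the translations act on the real parts as a lattice in $\R^n$. So $\Gamma$ acts freely and properly, and $M_\Gamma$ is a $T^n$-bundle over $T^{n-1}$. Its leaves are the images of the sets $\HH^{n-1}\times\{x\}$; they are dense, and $x$ is an affine transverse coordinate.

Since $\sigma_1(u)\cdots\sigma_n(u)=1$, the formula
\[
|\pa/\pa x|=y_1\cdots y_{n-1}
\]
defines a $\Gamma$-invariant metric on the normal bundle. Its leafwise curvature is
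\[
-2\sum_jdd^c\log y_j=\sum_j\frac{i\,dz_j\wedge d\ol z_j}{2y_j^2}>0 .
\]
Each side of $M_\Gamma$ is a quotient of $\HH^n$, which becomes a normal Stein space when its cusp point is added. For $n=2$ we recover the hyperbolic torus bundles in hyperbolic Inoue surfaces described in \cite{AB}.
\end{Example}

The next two examples show that the assumptions on the foliation in Theorem \ref{thm:surface} are needed. We do not classify the hypersurfaces that fail them.

\begin{Example}[Fuchsian circle bundles, cf. \cite{Brunella}]
Let $\Gamma_0\subset PSL(2,\R)$ be a torsion-free cocompact lattice. The ruled surface $(\HH\times\mathbb{CP}^1)/\Gamma_0$ contains the Levi flat hypersurface $(\HH\times\mathbb{RP}^1)/\Gamma_0$. The metric $|\pa/\pa x|=\Im z/|z-x|^2$ on its normal bundle is invariant and positive. The complement is 1-convex and there is no compact leaf, but the foliation is not transversely affine. In particular, Theorem \ref{thm:main} fails for $n=2$.
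\end{Example}

\begin{Example}[Hopf manifolds, cf. \cite{Nemirovski}]
In $(\C^n\setminus\{0\})/(z\sim2z)$, the hypersurface $\{\Im z_n=0\}$ is Levi flat and transversely affine. Each side is the product of $\C^{n-1}$ and an annulus, so the complement is Stein. There is a compact leaf $\{z_n=0\}$, and the normal bundle is not positive. Thus positivity cannot be replaced by 1-convexity of the complement in Theorem \ref{thm:main}.
\end{Example}

\end{document}
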